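\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\newtheorem*{conj1}{Conjecture 1}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\GZip}{\mathop{\text{$G$-{\tt Zip}}}\nolimits}
\newcommand{\GF}{\mathop{\text{$G$-{\tt ZipFlag}}}\nolimits}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Ocal}{\mathcal O}
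\newcommand{\Vcal}{\mathcal V}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Ycal}{\mathcal Y}
\newcommand{\Zcal}{\mathcal Z}
\newcommand{\Ascr}{\mathscr A}
\renewcommand{\AA}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\XX}{\mathbb X}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Wt}{\mathrm W}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\zip}{\mathsf{zip}}
\newcommand{\flag}{\mathsf{flag}}
\DeclareMathOperator{\Flag}{Flag}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{A cone theorem in every codimension for Shimura varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that on a proper Hodge-type Shimura variety in characteristic $p$, and on a Siegel variety, the tautological class of any effective cycle is a limit of classes of effective Hecke-stable cycles. The same holds on the flag space. For odd $p$ and $\QQ$-simple adjoint group, it follows that the closed cones of effective tautological classes coincide, in every codimension, with those of a stack of truncated local shtukas. In codimension one, this is the cone conjecture of Goldring--Koskivirta up to closure.
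\end{abstract}

\section*{Introduction}

Let $(\mathbf G,\mathbf X)$ be a Shimura datum of Hodge-type and let $p$ be a prime of good reduction. Write $S_K$ for the special fiber over $k=\overline{\FF}_p$ of the attached Shimura variety, $G$ for the reductive model of $\mathbf G$ at $p$, and $\mu$ for the Hodge cocharacter. The $p$-torsion of the universal abelian variety defines a smooth surjective map $\zeta\colon S_K\to\GZip^\mu$ to the stack of $G$-zips. The target depends only on $(G,\mu)$. Goldring and Koskivirta have proposed that it nevertheless governs the positivity properties of $S_K$. Their main prediction concerns the automorphic vector bundles $\Vcal_I(\lambda)$. Let $\Ccal(k)$, resp.\ $\Ccal_{\zip}$, be the set of weights $\lambda$ such that $\Vcal_I(N\lambda)$ has a nonzero section on $S_K$, resp.\ on $\GZip^\mu$, for some $N\geq1$.

\begin{conj1}[\cite{GK1}]
The cones $\Ccal(k)$ and $\Ccal_{\zip}$ are equal.
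\end{conj1}

This was established for Hilbert modular varieties and for several groups of small rank in \cite{DK1,GK1,GK3}. For Siegel varieties, Koskivirta bounded $\Ccal(k)$ from above in \cite{Kos1} and then proved the conjecture in \cite{Kos2}. Both papers use embedded Hilbert modular varieties, and \cite{Kos1} combines them with the density of ordinary Hecke orbits. The corresponding cones for the strata of Hilbert modular varieties are studied in \cite{Kos3,DK2}.

An automorphic form is a section of a line bundle on the flag space $\Flag_K$ of $S_K$. Conjecture 1 is therefore a statement about effective divisors. In this paper we consider effective cycles of arbitrary codimension. The Chern classes of automorphic line bundles generate the tautological ring $R^\bullet$ of $\Flag_K$. A subvariety $Z\subset\Flag_K$ of codimension $c$ has a tautological class $[Z]\in R^c$, which records its Chern numbers (section \ref{sec-taut}). Let
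\[
\Eff^c(\Flag_K)\subset R^c
\]
be the closed convex cone spanned by these classes, and define $\Eff^c(S_K)$ in the same way. Cooper and Goldring \cite{CG} related Conjecture 1 to the question of which effective tautological classes are non-negative combinations of strata. In general, the stack of $G$-zips has too few closed substacks to account for all effective classes. This happens already for curves on a Hilbert modular threefold (Example \ref{ex-hilbert}).

Our main result is that nothing is missing once the $p$-torsion is replaced by the $p^n$-torsion. Let $\Xcal_n$ be the stack of $n$-truncated local $G$-shtukas of type $\mu$, and let $\Fcal_n$ be its flag space (section \ref{sec-shtukas}). They have the same Chow rings as the stacks of $G$-zips and of $G$-zip flags. Their closed substacks span closed cones $\Eff^c(\Xcal_n)$ and $\Eff^c(\Fcal_n)$.

\begin{thm1}[Theorem \ref{thm-main}]
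Assume that $p>2$, that $\mathbf G^{\rm ad}$ is $\QQ$-simple, and that $S_K$ is proper or of Siegel-type. There is an integer $n$, depending only on $(G,\mu)$, such that for every $c$,
\[
\Eff^c(S_K)=\Eff^c(\Xcal_n)\qquad\text{and}\qquad\Eff^c(\Flag_K)=\Eff^c(\Fcal_n).
\]
In particular, these cones depend only on $(G,\mu)$.
\end{thm1}

Thus, an inequality between Chern numbers holds on all subvarieties of a given dimension as soon as it holds on those which are defined by a condition on the $p$-divisible group. When $S_K$ is proper, we prove the same statement for the cycles contained in any closed Ekedahl--Oort stratum, Newton stratum or flag stratum. For $c=1$, the divisors of $\Fcal_n$ all come from the stack of $G$-zip flags, and we obtain that $\Ccal(k)$ and $\Ccal_{\zip}$ span the same closed real cone (Corollary \ref{cor-cone}). Since we work with closed cones, we say nothing about Conjecture 1 for weights on the boundary.

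Theorem 1 has a consequence of Lefschetz type. Recall that the central leaves in the Newton stratum of $b$ have dimension $\langle2\rho,\nu_b\rangle$.

\begin{thm2}[Corollary \ref{cor-lefschetz}]
Under the same assumptions, the cone of $r$-dimensional effective classes of $S_K$ is spanned by subvarieties of the union of the Newton strata with $\langle2\rho,\nu_b\rangle\leq r$. For the Siegel variety of genus $g\geq2r$, it is spanned by subvarieties of the supersingular locus.
\end{thm2}

Both results are deduced from a degeneration theorem, which requires no assumption on $p$ or $\mathbf G$. Call a subvariety \emph{Hecke-finite} if it is an irreducible component of a closed subset stable by the prime-to-$p$ Hecke operators.

\begin{thm3}[Theorem \ref{thm-degen}]
Let $Y\subset\Flag_K$ be closed and Hecke-stable, and let $r\geq1$. The class of any $r$-dimensional subvariety of $Y$ is a limit of non-negative combinations of classes of $r$-dimensional subvarieties which are Hecke-finite in $Y$ or lie in the toroidal boundary of $Y$. If $S_K$ is of Siegel-type and $Y=\Flag_K$, the boundary is not needed.
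\end{thm3}

By a theorem of Hirschowitz (\cite{Hir}, see also \cite{FMSS}), an effective cycle on a complete variety with an action of a connected solvable group is rationally equivalent to an invariant effective cycle. Theorem 3 says that Hecke operators in characteristic $p$ behave like such a group. The difficulty is that they form a countable set, so there is no family along which to take a limit.

We construct a substitute for such a family. Let $x$ be the generic point of a subvariety $Z$, and let $y$ be a generic point of the closure of the Hecke orbit of $x$. The Dieudonn\'e modules at $x$ and $y$ are isomorphic. Modulo $p^{m+1}$, the isomorphism has a divisor of poles $\delta_m$. Compatibility with Frobenius forces $\delta_{m+1}\geq p\delta_m$. On the other hand, $\delta_m$ becomes semiample after adding a divisor which is independent of $m$, and it does not meet the Hecke correspondences. We deduce that the correspondences cut out by these semiample systems preserve Chern numbers up to an error $O(p^{-m})$. This step uses Siu's inequality, in the manner of Zhang's theorem on the essential minimum \cite{ZhS} and of Yuan's work on equidistribution \cite{Yuan}. The new correspondences move in linear systems. Specializing one of their equations to $\delta_m$ breaks the image of $Z$ into Hecke-finite cycles and cycles in smaller Newton strata. No Shimura subvarieties are needed for this. The Hecke orbit theorem of D'Addezio--van Hoften \cite{DvH} enters only when we pass from Theorem 3 to Theorem 1.

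\section{Shimura varieties}

\subsection{The flag space}

Varieties and subvarieties are always irreducible and reduced. Let $K=K_pK^p$, with $K_p=G(\ZZ_p)$ hyperspecial and $K^p$ sufficiently small. We denote by $S_K$ the geometric special fiber of the integral canonical model \cite{Kis1,KM}, and by $\Ascr\to S_K$ the abelian scheme given by a Hodge embedding. Fix a smooth projective toroidal compactification $S_K^\Sigma$ \cite{Mad}. A power of the Hodge line bundle $\omega$ is the pullback of an ample line bundle on the minimal compactification. The map $\zeta$ of \cite{ZhC} extends to $S_K^\Sigma$ by \cite[Theorem 6.2.1]{GK2}.

We follow the conventions of \cite{Kos1}. In particular, $P\subset G_k$ is the parabolic subgroup attached to $\mu$, with Levi subgroup $L$, and $T\subset B\subset P$ is a Borel pair. The Weyl groups of $G$ and $L$ are $W$ and $W_L$. The flag space $\pi\colon\Flag_K^\Sigma\to S_K^\Sigma$ classifies reductions to $B$ of the canonical $P$-torsor. We write $\Flag_K$ for its restriction to $S_K$ and $d$ for its dimension. Each $\lambda\in X^*(T)$ defines a line bundle $\Vcal_{\flag}(\lambda)$, whose direct image under $\pi$ is $\Vcal_I(\lambda)$. For $Y\subset\Flag_K$ closed, $\overline Y$ denotes the closure in $\Flag_K^\Sigma$.

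\subsection{Hecke operators}

Each element of $\mathbf G(\AA_f^p)$ defines a correspondence on $S_K$ and on $\Flag_K$ whose two projections are finite \'etale. The points obtained from a geometric point $x$ by these correspondences are its \emph{Hecke translates}. They form the Hecke orbit of $x$. A closed subset is \emph{Hecke-stable} if it contains the Hecke orbit of each of its geometric points.

\begin{definition}
A closed subvariety of $\Flag_K$ or $S_K$ is Hecke-finite if it is an irreducible component of a Hecke-stable closed subset.
\end{definition}

The correspondences send an irreducible component of a Hecke-stable closed subset to a union of components of the same dimension. Hence the Hecke translates of a Hecke-finite subvariety of dimension $r$ form a Hecke-stable closed subset of pure dimension $r$.

\subsection{Dieudonn\'e modules}\label{sec-dieudonne}

Write $\Wt$ for the Witt vectors and $\sigma$ for their Frobenius. A \emph{Dieudonn\'e module} on a variety $X$ will mean a finite locally free $\Wt(\Ocal)$-module $M$ on the perfection $X^{\perf}$, with a $\sigma$-linear map $F$ and a $\sigma^{-1}$-linear map $V$ such that $FV=VF=p$.

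The Dieudonn\'e crystal of $\Ascr$ extends to a logarithmic Dieudonn\'e crystal on $S_K^\Sigma$ (\cite[Ch.~VI]{FC}, \cite[\S1.3]{Mad}). We evaluate it on $\Wt(\Ocal)$, with the Teichm\"uller lift of the log structure, and pull back to $\Flag_K^\Sigma$. This gives a Dieudonn\'e module $M$ with the following properties.
\begin{itemize}
\item[(D1)] Over $\Flag_K$, it is the Dieudonn\'e module of $\Ascr[p^\infty]$.
\item[(D2)] The bundle $M/pM$ is the canonical extension of $H^1_{\rm dR}(\Ascr)$. The universal $B$-torsor is a closed subscheme of its frame bundle.
\item[(D3)] If $y$ is a Hecke translate of $x$, the corresponding prime-to-$p$ quasi-isogeny induces an isomorphism $M_x\to M_y$ which respects the $B$-torsors. If $x$ and $y$ are the generic points of two morphisms $X\to\Flag_K^\Sigma$ with $X$ normal, this isomorphism extends to $x^*M\simeq y^*M$.
\end{itemize}
The last assertion is the Hecke-equivariance of canonical extensions. It follows from the functoriality of the logarithmic Dieudonn\'e crystal in \cite[\S1.3]{Mad}. When $S_K$ is proper, only classical Dieudonn\'e theory is involved.

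\subsection{Tautological classes}\label{sec-taut}

Let $R^\bullet$ be the quotient of $\Sym(X^*(T)_\RR)$ by the ideal generated by the $W$-invariants of positive degree. By \cite{Bro,WZ}, the real Chow rings of $\GF^\mu$ and $\GZip^\mu$ are $R^\bullet$ and $(R^\bullet)^{W_L}$. In particular, $R^\bullet$ maps to the real Chow ring of $\Flag_K^\Sigma$. The ring $R^\bullet$ satisfies Poincar\'e duality, with top degree $d$. The degree map $R^d\to\RR$ is nonzero because $\omega$ is big and nef.

Let $Z$ be a subvariety of $\Flag_K$ or $\Flag_K^\Sigma$ of dimension $r$ and codimension $c$. By duality, there is a unique class $[Z]\in R^c$ such that
\[
\deg([Z]\cdot\beta)=\beta\cdot\overline Z\qquad\text{for all }\beta\in R^r.
\]
For $Y\subset\Flag_K$ closed, let $\Eff^c(Y)$ be the closed convex cone spanned by the classes $[Z]$ with $Z\subset Y$. The codimension is always measured in $\Flag_K$. We make the same definitions on $S_K$, using $(R^\bullet)^{W_L}$. A closely related projection for Siegel varieties is studied in \cite{CMOP}. By (D3), the class of a component of a Hecke translate of $Z$ is a positive multiple of $[Z]$.

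\begin{example}\label{ex-hilbert}
Consider a Hilbert modular threefold at an inert prime. The partial Hasse invariants have classes $p\omega_{i-1}-\omega_i$ for $i\in\ZZ/3\ZZ$, and $\omega_i^2=0$. Up to a positive factor, the degrees of $(\omega_0,\omega_1,\omega_2)$ on the one-dimensional Ekedahl--Oort strata are thus $(-p,p^2,1)$ and its cyclic permutations. The strata of dimension two are $\PP^1$-bundles \cite{TX}, whose fibers have degrees $(-1,p,0)$ and its cyclic permutations. One has
\[
(p^3-1)\,(-p,p^2,1)=p^4\,(-1,p,0)+p^2\,(0,-1,p)+(p,0,-1).
\]
Hence the one-dimensional strata lie in the interior of the cone spanned by the fibers, and do not span $\Eff^2(S_K)$.
\end{example}

\section{Polar divisors}

\subsection{Divisors on a field}

Let $\Omega$ be an algebraically closed field of finite transcendence degree over $k$. A \emph{model} of $\Omega$ is a normal projective $k$-variety $X$ with an embedding $k(X)\subset\Omega$ over which $\Omega$ is algebraic. Let $\Div(\Omega)$ be the direct limit, under pullback, of the spaces of $\QQ$-Cartier $\QQ$-divisors on the models. It makes sense to say that an element of $\Div(\Omega)$ is effective, nef, big or semiample. We compute intersection numbers on a sufficiently high model, and divide by its degree over a fixed model. The product of a pseudo-effective divisor with nef divisors is non-negative. We use this constantly.

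By a valuation we mean a real valuation $v$ of $\Omega$ which is trivial on $k$. Its valuation ring is $\Ocal_v$. For $D\in\Div(\Omega)$, let $v(D)$ be the value of a local equation of $D$ at the center of $v$. Then $D\geq0$ if and only if $v(D)\geq0$ for all $v$. Blowing up shows that two divisors have a maximum, which satisfies $v(\max(D,D'))=\max(v(D),v(D'))$. A divisor is semiample if and only if a positive multiple of it is the maximum of finitely many principal divisors. Therefore, a finite maximum of semiample divisors is semiample.

\subsection{Definition and first properties}

Let $v$ be a valuation and let $a=\sum_j[a_j]p^j\in\Wt(\Omega)$. Put $v_m(a)=\min_{j\leq m}v(a_j)$. For $t\in\Omega^\times$, one has $v_m(a)\geq v(t)$ if and only if $a\in[t]\Wt(\Ocal_v)+p^{m+1}\Wt(\Omega)$. It follows that
\begin{equation}\label{eq-witt}
\begin{aligned}
v_m(a+b)&\geq\min(v_m(a),v_m(b)),&\qquad v_m(\sigma a)&=p\,v_m(a),\\
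v_m(ab)&\geq\min_{i+j=m}\big(v_i(a)+v_j(b)\big),&\qquad v_{m+1}(pa)&=v_m(a).
\end{aligned}
\end{equation}
For a matrix, we let $v_m$ be the minimum over its entries.

Let $M_1,M_2$ be Dieudonn\'e modules on a model of $\Omega$, and let $\phi\colon M_{1,\Omega}\to M_{2,\Omega}$ be an isomorphism between their geometric generic fibers. For each $v$, write $\phi$ as a matrix in $\Wt(\Ocal_v)$-bases of $M_1$ and $M_2$, and set
\[
\delta_m(\phi)(v)=\max\big(0,\,-v_m(\phi),\,-v_m(\phi^{-1})\big).
\]
By \eqref{eq-witt}, this does not depend on the bases. It vanishes if and only if $\phi$ modulo $p^{m+1}$ extends to an isomorphism over $\Ocal_v$.

\begin{lemma}\label{lem-growth}
One has $\delta_{m+1}(\phi)\geq p\,\delta_m(\phi)$.
\end{lemma}

\begin{proof}
Let $F_1,F_2$ be the matrices of $F$. Then $\phi F_1=F_2\,\sigma(\phi)$, so $p\,\sigma(\phi)=(pF_2^{-1})\,\phi\,F_1$. The matrices $pF_2^{-1}$ and $F_1$ have entries in $\Wt(\Ocal_v)$. By \eqref{eq-witt}, we get $p\,v_m(\phi)\geq v_{m+1}(\phi)$. The same applies to $\phi^{-1}$.
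\end{proof}

\begin{lemma}\label{lem-triangle}
Let $M_1,M_2,M_3$ be Dieudonn\'e modules with compatible isomorphisms $\phi_{ij}$ between their geometric generic fibers. Write $\delta_m^{ij}=\delta_m(\phi_{ij})(v)$. If $\delta_m^{12}\geq3\delta_m^{23}$, then
\[
|\delta_m^{12}-\delta_m^{13}|\leq\delta_0^{23}.
\]
\end{lemma}

\begin{proof}
Put $a=\delta_m^{12}$, $b=\delta_m^{13}$ and $s=\delta_m^{23}$. By \eqref{eq-witt} and Lemma \ref{lem-growth},
\[
b\leq\max_{i+j=m}(\delta_i^{12}+\delta_j^{23})\leq\max\big(a+\delta_0^{23},\ a/p+s\big).
\]
The same inequality holds with $a$ and $b$ exchanged. In particular $|a-b|\leq s$. If $a\geq3s$, then $a$ and $b$ are both at least $2s$. Hence $a/p+s\leq a$ and $b/p+s\leq b$, and the result follows.
\end{proof}

\subsection{Positivity}

Let $M_1$ be a Dieudonn\'e module on a projective variety $X$ and let $A$ be a Cartier divisor. We write $M_1(A)$ for the twist of $M_1$ by the Teichm\"uller lift of $\Ocal(A)$. If $a$ is a local equation of $A$, it is locally equal to $[a]^{-1}M_1$. We say that $A$ is \emph{adapted} to $M_1$ if it is effective and very ample, and if $M_1(A)/p^{m+1}$ and $M_1^\vee(A)/p^{m+1}$ are globally generated for all $m\geq0$. The following argument is standard in the theory of Frobenius amplitude \cite{Ara}.

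\begin{lemma}\label{lem-adapted}
Adapted divisors exist.
\end{lemma}

\begin{proof}
By Serre vanishing, ample line bundles have no higher cohomology on $X^{\perf}$. The vector bundle $\overline M=M_1/pM_1$ descends to a finite Frobenius cover of $X$, so it has a left resolution $\Lcal_\bullet$ by finite sums of line bundles. This resolution is locally split, hence remains exact on $X^{\perf}$. Take $A$ so ample that $\Lcal_0(A)$ is globally generated and that the summands of $\Lcal_i(A)$ are ample for $i\leq\dim X$. Then $\overline M(A)$ is globally generated, and $H^1(X^{\perf},\overline M(A))=0$ by dimension shifting.

All graded pieces of the $p$-adic filtration of $M_1(A)$ are isomorphic to $\overline M(A)$. Hence the sections of $\overline M(A)$ lift modulo $p^{m+1}$, and the lifts generate by Nakayama's lemma. We argue in the same way for $M_1^\vee$.
\end{proof}

\begin{proposition}\label{prop-semiample}
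Suppose that, for $i=1,2$, the module $M_i$ is pulled back from a projective variety, and that $A_i\in\Div(\Omega)$ is the pullback of an adapted divisor not containing the image. Then $\delta_m(\phi)$ is the function attached to an effective element of $\Div(\Omega)$, and $\delta_m(\phi)+A_1+A_2$ is semiample for all $m$.
\end{proposition}

\begin{proof}
Choose finitely many sections $s$ of $M_1(A_1)$ and $t$ of $M_2^\vee(A_2)$ modulo $p^{m+1}$ which generate. They generate over each $\Ocal_v$, so
\[
\min_{s,t}v_m(\langle t,\phi s\rangle)=v_m(\phi)-v(A_1)-v(A_2).
\]
Do the same for $\phi^{-1}$, using $M_2(A_2)$ and $M_1^\vee(A_1)$. Let $c_1,\dots,c_l\in\Omega^\times$ be the nonzero Teichm\"uller coordinates of all these pairings. Then
\begin{equation}\label{eq-max}
\delta_m(\phi)+A_1+A_2=\max\big(A_1+A_2,\,-\dv(c_1),\dots,-\dv(c_l)\big).
\end{equation}
The right-hand side is a finite maximum of semiample divisors.
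\end{proof}

\subsection{Growth of intersection numbers}

Let $\Omega\subset\Omega'$ be algebraically closed fields, with $\Omega$ of transcendence degree $r\geq1$ over $k$ and $\Omega'$ of transcendence degree $e\geq1$ over $\Omega$. Let $A$ be an effective very ample divisor on a model $X$ of $\Omega$. Let $A'$ and $\delta_0,\delta_1,\dots$ be effective elements of $\Div(\Omega')$. We assume the following.
\begin{itemize}
\item[(H1)] For all $m$, one has $\delta_{m+1}\geq p\delta_m$, and $H_m=\delta_m+A+A'$ is nef.
\item[(H2)] The divisor $\delta_0+A$ is big.
\item[(H3)] For each $m$, on every sufficiently high model $X'$ of $\Omega'$, the $r$-dimensional closed subvarieties $\Gamma\subset X'$ which dominate $X$ and do not meet $\Supp(\delta_m)$ have a Zariski dense union.
\end{itemize}
Put $d_m=H_m^e\cdot A^r$. This number is positive, since $H_m$ is nef and big.

\begin{proposition}\label{prop-estimate}
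Let $N\in\Div(\Omega')$ be nef. As $m\to\infty$, one has
\[
\delta_0\cdot H_m^e\cdot N^{r-1}=O(p^{-m}d_m)\qquad\text{and}\qquad H_m^{e-i}\cdot N^{r+i}=O(p^{-m}d_m)\quad(1\leq i\leq e).
\]
\end{proposition}

\begin{proof}
We may enlarge $N$, and assume that $N-A$ is nef. By (H2), there is a rational number $C>0$ such that $C(\delta_0+A)-A'$ and $C(\delta_0+A)-N$ are $\QQ$-linearly equivalent to effective divisors. We first show that
\begin{equation}\label{eq-siu}
H_m^{e+1}\cdot A^{r-1}\leq(e+1)(C+2)\,d_m.
\end{equation}
A subvariety $\Gamma$ as in (H3) meets neither $\Supp(\delta_m)$ nor $\Supp(\delta_0)$. By the choice of $C$, if $\Gamma$ is not contained in a certain proper closed subset, then
\begin{equation}\label{eq-small}
H_m\cdot A^{r-1}\cdot\Gamma\leq(C+1)\,A^r\cdot\Gamma.
\end{equation}
Let $X_1$ be the curve cut out by the generic $(r-1)$-tuple of members of $|A|$. It is defined over the function field of $|A|^{r-1}$. The scheme $X_1'=X'\times_XX_1$ is integral and projective of dimension $e+1$ over this field, and the curves $\Gamma\times_XX_1$ are dense in it. Intersection numbers on $X_1'$ are obtained from those on $X'$ by multiplying with $A^{r-1}$. Siu's inequality \cite[Theorem 2.2.15]{Laz}, which holds over any field, says that a difference $D-D'$ of nef divisors in dimension $e+1$ is big if $D^{e+1}>(e+1)D^e\cdot D'$. Suppose that \eqref{eq-siu} fails. Then $H_m-(C+2)A$ is big on $X_1'$, so it has non-negative degree on every curve not contained in some proper closed subset. This contradicts \eqref{eq-small}.

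Next, put $s_i=H_m^e\cdot(H_m+N)^i\cdot A^{r-i}$. We have $s_i\geq s_0=d_m$. Since $CH_m-N$ is pseudo-effective, \eqref{eq-siu} gives $s_1=O(d_m)$. The sequence $(s_i)$ is log-concave by the Khovanskii--Teissier inequalities \cite[\S1.6]{Laz}. Hence $s_r\leq s_0(s_1/s_0)^r=O(d_m)$. In particular,
\begin{equation}\label{eq-bounded}
H_m^{e+1}\cdot N^{r-1}=O(d_m)\qquad\text{and}\qquad H_m^e\cdot N^r=O(d_m).
\end{equation}
By (H1) we have $\delta_0\leq p^{-m}H_m$, so the first assertion follows.

For the second, put $t_j=H_m^{e-1}\cdot N^{r+1-j}\cdot A^j$. For $j\leq r$, we bound one factor $N$ by $C(\delta_0+A)$ and obtain
\[
t_j\leq C\big(p^{-m}H_m^e\cdot N^r+t_{j+1}\big).
\]
Since $t_{r+1}=0$, \eqref{eq-bounded} gives $t_0=O(p^{-m}d_m)$. This is the case $i=1$. The other cases follow by bounding factors $N$ by $CH_m$.
\end{proof}

\section{Degeneration of cycles}

\subsection{Statement}

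In this section, $p$ is any prime of good reduction and $(\mathbf G,\mathbf X)$ is any datum of Hodge-type.

\begin{theorem}\label{thm-degen}
Let $Y\subset\Flag_K$ be closed and Hecke-stable, and let $Z\subset Y$ be a subvariety of dimension $r\geq1$.
\begin{itemize}
\item[\rm(1)] The class $[Z]$ lies in the closed convex cone spanned by the $r$-dimensional Hecke-finite subvarieties of $Y$ and the $r$-dimensional subvarieties of $\overline Y\setminus Y$.
\item[\rm(2)] If $S_K$ is of Siegel-type, then $[Z]$ lies in the closed convex cone spanned by the $r$-dimensional Hecke-finite subvarieties of $\Flag_K$.
\end{itemize}
\end{theorem}

The Newton polygon of a subvariety of $\Flag_K$ will mean that of $\Ascr$ at its generic point. There are only finitely many Newton polygons, so part (1) follows by induction from the next result.

\begin{proposition}\label{prop-step}
The class $[Z]$ is a limit of non-negative combinations of classes of $r$-dimensional subvarieties of $\overline Y$, each of which is contained in the boundary, or is the closure of a Hecke-finite subvariety, or has a Newton polygon strictly more special than that of $Z$.
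\end{proposition}

\subsection{The generic Hecke translate}\label{sec-generic}

Let $\Omega$ be an algebraic closure of $k(Z)$ and let $x\in\Flag_K(\Omega)$ be the tautological point. Consider the Zariski closure of the Hecke orbit of $x$ in $\Flag_{K}\otimes_k\Omega$. Let $O$ be an irreducible component of maximal dimension $e$. If $e=0$, the orbit is finite, so $Z$ is Hecke-finite and there is nothing to prove. We assume from now on that $e\geq1$. Let $\Omega'$ be an algebraic closure of $\Omega(O)$ and let $y\in\Flag_K(\Omega')$ be the tautological point.

Let $\Ical_m\to O^{\perf}$ be the perfect scheme of module isomorphisms from $M_x/p^{m+1}$ to $M/p^{m+1}$. It is affine over $O^{\perf}$ and is the perfection of a scheme of finite type over $\Omega$. Put $\Ical=\varprojlim\Ical_m$. By (D3), the Hecke translates of $x$ which lie in $O$ give $\Omega$-points of $\Ical$. We call them \emph{Hecke points}. Let $\Jcal\subset\Ical$ be their reduced Zariski closure, and let $\Jcal_m\subset\Ical_m$ be the closure of their images.

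Two closed conditions hold at all Hecke points, hence on $\Jcal$: the isomorphism commutes with $F$, and it respects the $B$-torsors modulo $p$. Homomorphisms between Dieudonn\'e modules over an algebraically closed field do not change when the field is extended. Moreover, the isomorphism determines the flag. We obtain:
\begin{itemize}
\item[($*$)] The residue field of any point of $\Jcal$ is algebraic over the residue field of its image in $S_K\otimes_k\Omega$.
\end{itemize}
The maps $\Jcal\to O^{\perf}$ and $\Jcal\to\Jcal_m$ are affine and dominant, so generic points lift along them. Choose $\xi\in\Jcal$ above the generic point of $O$. By ($*$), we can embed its residue field in $\Omega'$. This gives an isomorphism of Dieudonn\'e modules
\[
\phi\colon M_x\otimes_{\Wt(\Omega)}\Wt(\Omega')\longrightarrow M_y
\]
which respects the $B$-torsors. We put $\delta_m=\delta_m(\phi)\in\Div(\Omega')$.

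\begin{lemma}\label{lem-hyp}
Let $A$ be an effective very ample divisor on a model $X$ of $\Omega$.
\begin{itemize}
\item[\rm(1)] For each $\lambda\in X^*(T)$, the class $y^*c_1(\Vcal_{\flag}(\lambda))-x^*c_1(\Vcal_{\flag}(\lambda))$ is represented by a divisor $\Theta$ with $-C\delta_0\leq\Theta\leq C\delta_0$ for some $C>0$.
\item[\rm(2)] Conditions {\rm(H2)} and {\rm(H3)} hold.
\end{itemize}
\end{lemma}

\begin{proof}
Work on a model on which $x$, $y$ and $\delta_0$ are defined. Outside $\Supp(\delta_0)$, the map $\phi$ modulo $p$ is an isomorphism of vector bundles. By (D2), it identifies the two $B$-torsors there. Hence the divisor $\Theta$ of the induced rational map of line bundles is supported in $\Supp(\delta_0)$. This proves (1).

By ($*$), the map from this model to the product of $X$ with the minimal compactification of $S_K$ is generically finite onto its image. Hence $A+y^*\omega$ is big. Applying (1) to $\omega$, we find that $C(\delta_0+A)-(A+y^*\omega)$ is pseudo-effective for large $C$. This proves (H2).

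Let $\xi_m$ be the image of $\xi$ in $\Jcal_m$, and let $J$ be an irreducible component of $\Jcal_m$ containing it. Then $J$ dominates $O$. Its generic point lifts to $\Jcal$, so $\dim J=e$ by ($*$). Therefore $\xi_m$ is the generic point of $J$. The Hecke points are dense in $J$, because they are dense in the noetherian space $\Jcal_m$.

Let $X'$ be a sufficiently high model of $\Omega'$. The component of $X'\times_X\operatorname{Spec}\Omega$ determined by $\Omega'$ has, after perfection, a dominant generically finite rational map to $J$. Hence the lifts of Hecke points are dense in this component. The closure $\Gamma\subset X'$ of such a lift has dimension $r$ and dominates $X$, and these subvarieties are dense in $X'$. Discard those which are contained in the support of one of the divisors in \eqref{eq-max}. Generating sections restrict to generating sections, so \eqref{eq-max} shows that the pullback of $\delta_m$ to the normalization of $\Gamma$ is the polar divisor of the corresponding Hecke isomorphism. It is zero by (D3). Since $\delta_m$ is effective, $\Gamma$ does not meet its support.
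\end{proof}

\subsection{An auxiliary Dieudonn\'e module}

We compare $x^*M$ and $y^*M$ with a third module, whose Newton polygon is constant. Its construction is the one underlying Oort's isogeny leaves \cite{Oort}. By the Dieudonn\'e--Manin classification, there are a $p$-divisible group $\XX$ over $k$ and an isogeny $\XX_\Omega\to\Ascr_x[p^\infty]$. The finite subgroup schemes of $\XX$ of given order are parametrized by a projective $k$-scheme. Hence the kernel extends to a finite flat subgroup over some model of $\Omega$. Let $M^\circ$ be the Dieudonn\'e module of the quotient. Its geometric generic fiber is identified with $M_x$, and, through $\phi$, with $M_y$ over $\Omega'$. We write
\[
\delta_m'\in\Div(\Omega)\qquad\text{and}\qquad\delta_m''\in\Div(\Omega')
\]
for the polar divisors of $M^\circ_\Omega\simeq M_x$ and of $M^\circ_{\Omega'}\simeq M_y$.

\begin{lemma}\label{lem-nojump}
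Let $v$ be a valuation of $\Omega'$. Suppose that $y$ specializes at $v$ to a point of $\Flag_K$ with the same Newton polygon as $x$. Then $v(\delta_m'')=0$ for all $m$.
\end{lemma}

\begin{proof}
The ring $\Ocal_v$ is perfect and strictly henselian. Over such a ring, a $p$-divisible group with constant Newton polygon is isogenous to a constant one (\cite[Lemma 4.3.15]{CS}, based on \cite{OZ}). Hence $y^*M[1/p]$ and $M^\circ[1/p]$ are both constant over $\Ocal_v$. A homomorphism between constant isocrystals over $\Omega'$ is defined over $k$. It follows that the isomorphism $M^\circ_{\Omega'}\simeq M_y$ and its inverse have entries in $\Wt(\Ocal_v)[1/p]\cap\Wt(\Omega')=\Wt(\Ocal_v)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-step}}

Fix a model $X$ of $\Omega$ on which $x$ and $M^\circ$ are defined. Let $A$ be twice a divisor on $X$ adapted to both $x^*M$ and $M^\circ$. Let $A'$ be the pullback by $y$ of a general divisor on $\Flag_K^\Sigma$ adapted to $M$. By Proposition \ref{prop-semiample}, the divisors
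\[
H_m=\delta_m+A+A'\in\Div(\Omega')\qquad\text{and}\qquad H_m'=\delta_m'+A\in\Div(\Omega)
\]
are semiample. By Lemmas \ref{lem-growth} and \ref{lem-hyp}, Proposition \ref{prop-estimate} applies.

Let $\beta\in R^r$ be a product of first Chern classes of automorphic line bundles. Such products span $R^r$. Fix a divisor $N$, ample on some model and independent of $m$, such that $N-A$, $N-A'$ and $N-\delta_0''$ are nef, and such that $N\pm x^*\ell$ and $N\pm y^*\ell$ are nef for each factor $\ell$ of $\beta$. In an intersection product with one effective cycle and nef divisors, we may then bound each factor $x^*\ell$ or $y^*\ell$ by $N$ in absolute value. We write $\approx$ for equality up to $O(p^{-m}d_m)$.

\medskip\noindent\emph{Step 1: moving $Z$.}
By the projection formula, there is a constant $\kappa>0$, independent of $m$ and $\beta$, such that $x^*\beta\cdot H_m^e=\kappa\,d_m\,(\beta\cdot\overline Z)$. We replace the factors of $x^*\beta$ by those of $y^*\beta$ one at a time. By Lemma \ref{lem-hyp}(1), the error is bounded by a constant times $\delta_0\cdot H_m^e\cdot N^{r-1}$. Replacing one factor $H_m$ by $\delta_m$ then introduces an error of at most $2H_m^{e-1}\cdot N^{r+1}$. Proposition \ref{prop-estimate} gives
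\begin{equation}\label{eq-move}
\kappa\,d_m\,(\beta\cdot\overline Z)\ \approx\ y^*\beta\cdot\delta_m\cdot H_m^{e-1}.
\end{equation}

Choose a model $X_m$ of $\Omega$ over $X$ on which a multiple of $H_m'$ is Cartier and base point free. Choose a model $X_m'$ of $\Omega'$ over $X_m$ on which $y$ and all the divisors above are defined, as well as
\[
D^+=\max(\delta_m-3\delta_m'',0)\qquad\text{and}\qquad D^-=\max(3\delta_m''-\delta_m,0).
\]
Write $\delta_m=\sum_Ea_EE$ on $X_m'$, with $a_E>0$. Call $E$ \emph{special} if $y(E)$ lies in the boundary or has a Newton polygon different from that of $Z$. In the second case the polygon is strictly more special, by Grothendieck's specialization theorem. Call the other components \emph{general}.

\medskip\noindent\emph{Step 2: replacing $H_m$ by $H_m'$ on the general components.}
Let $E$ be general. By Lemma \ref{lem-nojump}, $E$ is not a component of $\delta_m''$ or of $\delta_0''$. In particular $E\subset\Supp(D^+)$. The supports of $D^+$ and $D^-$ are disjoint, so $\delta_m\geq3\delta_m''$ on an open neighborhood of $E$. By Lemma \ref{lem-triangle}, on this neighborhood we have
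\begin{equation}\label{eq-near}
-\delta_0''\ \leq\ \delta_m-\delta_m'\ \leq\ \delta_0''.
\end{equation}
Hence $E$ is a component of the pullback of $\delta_m'$, with multiplicity $a_E$, and the inequalities \eqref{eq-near} can be restricted to $E$. Now $H_m-H_m'=\delta_m-\delta_m'+A'$. For any product $\Xi$ of $r+e-2$ nef divisors, we deduce
\[
|E\cdot(H_m-H_m')\cdot\Xi|\leq2\,E\cdot N\cdot\Xi,\qquad\text{and so}\qquad E\cdot H_m'\cdot\Xi\leq E\cdot(H_m+2N)\cdot\Xi.
\]
If $e\geq2$, factor $H_m-H_m'$ out of $H_m^{e-1}-H_m'^{\,e-1}$ and sum over the general components. Since $\sum a_EE\leq H_m$, we obtain
\[
\Big|\sum_{E\text{ general}}a_E\;y^*\beta\cdot E\cdot\big(H_m^{e-1}-H_m'^{\,e-1}\big)\Big|\leq2(e-1)\,H_m\cdot(H_m+2N)^{e-2}\cdot N^{r+1}.
\]
This is $O(p^{-m}d_m)$ by Proposition \ref{prop-estimate}. If $e=1$, the left-hand side is zero. Thus \eqref{eq-move} becomes
\begin{equation}\label{eq-final}
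\kappa\,d_m\,(\beta\cdot\overline Z)\ \approx\ y^*\beta\cdot Z_m,\qquad
Z_m=\sum_{E\text{ special}}a_E\,E\cdot H_m^{e-1}+\sum_{E\text{ general}}a_E\,E\cdot H_m'^{\,e-1}.
\end{equation}

\medskip\noindent\emph{Step 3: the components of $y_*Z_m$.}
Since $H_m$ and $H_m'$ are semiample, $Z_m$ is represented by an effective $r$-cycle. Its image lies in $\overline Y$, because $Y$ is closed and Hecke-stable. The terms with $E$ special give subvarieties which lie in the boundary or have a strictly more special Newton polygon.

To treat the other terms, let $\Pi\subset X_m\times\Flag_K$ be the Zariski closure of the Hecke orbit of $x$. It is stable by the Hecke operators acting on the second factor, since these are finite \'etale. Each component of $\Pi$ dominates $X_m$ and has dimension at most $r+e$. Hence
\[
\Pi_1=\Pi\cap\big(\Supp(\delta_m')\times\Flag_K\big)
\]
has dimension at most $r+e-1$. Let $D_1,\dots,D_{e-1}\subset X_m$ be general members of a base point free multiple of $H_m'$. Their preimages cut $\Pi_1$ and every general $E$ properly. Let $Y_m$ be the image in $\Flag_K$ of the part of $\Pi_1$ lying over $D_1\cap\dots\cap D_{e-1}$. It is closed because $X_m$ is proper. It is Hecke-stable, contained in $Y$, and of dimension at most $r$.

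By Step 2, a general $E$ lies over $\Supp(\delta_m')$. Therefore, each component of $y_*(E\cdot D_1\cdots D_{e-1})$ which is not in the boundary is the closure of an $r$-dimensional subvariety of $Y_m$. Such a subvariety is a component of $Y_m$, so it is Hecke-finite.

Finally, we may choose $N$ and the models for a finite set of products $\beta$ spanning $R^r$. Dividing \eqref{eq-final} by $\kappa d_m$, we see that positive multiples of the classes of $y_*Z_m$ converge to $[Z]$. This proves Proposition \ref{prop-step}, and hence Theorem \ref{thm-degen}(1).\qed

\subsection{The Siegel case}

Assume that $S_K$ is the Siegel variety of genus $g$. Then $\Flag_K^\Sigma$ is the bundle of full flags in the Hodge bundle, and $R^\bullet$ is generated by the classes of the graded pieces. The $p$-rank of a semi-abelian variety is the sum of its toric rank and the $p$-rank of its abelian part. It can only drop under specialization.

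\begin{lemma}\label{lem-boundary}
Let $Z$ be an $r$-dimensional subvariety of the boundary of $\Flag_K^\Sigma$, of generic $p$-rank $f$. Then $[Z]$ is a non-negative combination of classes of $r$-dimensional subvarieties of $\Flag_K$ of generic $p$-rank less than $f$.
\end{lemma}

\begin{proof}
Consider triples $(U,\Gcal,s)$, where $U$ is a projective variety of dimension $r$, $\Gcal$ is a semi-abelian scheme on $U$ pulled back from a toroidal compactification of a Siegel variety of genus $h\leq g$, and $s$ is a full flag in $\omega_\Gcal\oplus\Ocal^{g-h}$. Here $\omega_\Gcal$ is the bundle of invariant differentials. A triple has Chern numbers, formed from the graded pieces of $s$. Replacing $U$ by an alteration multiplies them by a positive integer. The variety $Z$ gives a triple with $h=g$.

Suppose that the generic fiber of $\Gcal$ has toric rank $t>0$. After an alteration, $U$ is normal, the toric part is split and extends to a closed subtorus of $\Gcal$, and the quotient $\Gcal'$ is pulled back from a toroidal compactification in genus $h-t$ (\cite[I.2.7, I.2.9]{FC}). We obtain an exact sequence
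\[
0\to\omega_{\Gcal'}\to\omega_\Gcal\to\Ocal^t\to0.
\]
Scaling the extension class gives a family of bundles over $\AA^1$, constant away from $0$ and split at $0$. View $s$ as a section of the flag bundle. Its limit at $0$ is an effective $r$-cycle on the flag bundle of $\omega_{\Gcal'}\oplus\Ocal^{g-h+t}$, with the same Chern numbers. Each component of this cycle defines a triple of genus $h-t$, whose generic $p$-rank is strictly smaller than before.

Repeating this, we express the Chern numbers of $Z$ as a non-negative combination of those of triples for which $\Gcal$ is generically abelian, of $p$-rank less than $f$. For such a triple, let $E_0$ be a supersingular elliptic curve over $k$. The Hodge bundle of $\Gcal\times E_0^{g-h}$ is $\omega_\Gcal\oplus\Ocal^{g-h}$. After an alteration, this semi-abelian scheme and the flag $s$ define a morphism $U\to\Flag_K^\Sigma$. Its image meets $\Flag_K$ and has generic $p$-rank less than $f$. The Chern numbers of the triple are a positive multiple of those of the image, or are zero if the image has dimension less than $r$.
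\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-degen}(2)]
We use induction on the generic $p$-rank $f$ of $Z$. Apply part (1) to the locus $Y$ where the $p$-rank is at most $f$. The subvarieties of $\overline Y\setminus Y$ have $p$-rank at most $f$, and there are none if $f=0$. By Lemma \ref{lem-boundary}, their classes are covered by the induction hypothesis.
\end{proof}

\section{The cone theorem and consequences}

From now on, we assume that $p>2$ and that $\mathbf G^{\rm ad}$ is $\QQ$-simple.

\subsection{Truncated local shtukas}\label{sec-shtukas}

We pass to perfections, which changes neither closed subsets nor real Chow rings. Let $L^+G$ be the Witt vector positive loop group, and let $L^{\geq n}G$ be its $n$-th congruence subgroup. We define
\[
\Xcal_n=\Big[\big(L^+G/L^{\geq n'}G\big)\ \Big\backslash\ \big(L^+G\,\mu(p)\,L^+G/L^{\geq n}G\big)\Big],
\]
where the action is by $\sigma$-conjugation and $n'$ is large compared with $n$. This is the stack of restricted local shtukas of \cite[\S5.3]{XZ}, whose normalization of $\mu$ we adopt here. The choice of $n'$ plays no role. The Dieudonn\'e module with its tensors defines a factorization
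\[
S_K\xrightarrow{\ \zeta_n\ }\Xcal_n\longrightarrow\GZip^\mu
\]
of $\zeta$. Put $\Fcal_n=\Xcal_n\times_{\GZip^\mu}\GF^\mu$, and write again $\zeta_n\colon\Flag_K\to\Fcal_n$. We need the following known facts.
\begin{itemize}
\item[(S1)] The map $\zeta_n$ is perfectly smooth, hence open (\cite[Proposition 7.2.4]{XZ}, \cite[Theorem 4.4.3]{SYZ}). It is surjective, by the non-emptiness of Newton strata \cite{KMS} and \cite[Proposition 1.4.4]{Kis2}.
\item[(S2)] The stack $\Xcal_n$ is the quotient of $L^+G/L^{\geq n}G$ by an extension of the zip group by a connected unipotent group, and the map to $\GZip^\mu$ is induced by reduction modulo $p$ (see \cite[\S5.3]{XZ}). Thus this map is perfectly smooth with irreducible fibers. By homotopy invariance, the real Chow rings of $\Fcal_n$ and $\Xcal_n$ are $R^\bullet$ and $(R^\bullet)^{W_L}$.
\item[(S3)] There is an integer $n$, depending only on $(G,\mu)$, such that for every $k$-point $b$ of $L^+G\,\mu(p)\,L^+G$, all elements of $b\,L^{\geq n}G(k)$ are $\sigma$-conjugate to $b$ under $L^{\geq1}G(k)$ (\cite[Main Theorem A and \S3.1]{Vas}).
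\end{itemize}
We fix $n$ as in (S3). Then two $k$-points of $\Flag_K$ have the same image in $\Fcal_n$ if and only if their Dieudonn\'e modules are isomorphic, compatibly with tensors and flags. For a closed subset $\Ycal\subset\Fcal_n$, let $\Eff^c(\Ycal)\subset R^c$ be the closed convex cone spanned by the irreducible closed substacks of $\Ycal$ of codimension $c$ in $\Fcal_n$. Define $\Eff^c(\Xcal_n)$ similarly.

\subsection{Hecke-stable subsets}

\begin{proposition}\label{prop-stable}
The Hecke-stable closed subsets of $\Flag_K$ (resp.\ $S_K$) are exactly the preimages of the closed subsets of $\Fcal_n$ (resp.\ $\Xcal_n$).
\end{proposition}

\begin{proof}
It suffices to treat $\Flag_K$. Preimages are clearly Hecke-stable. As $\zeta_n$ is open and surjective, it remains to show that the Hecke orbit of each $x\in\Flag_K(k)$ is dense in $\zeta_n^{-1}(\zeta_n(x))$.

Let $C$ be the central leaf of $\pi(x)$ and let $\mathrm{Ig}\to C$ be its Igusa variety \cite{Ham}. It parametrizes the tensor-preserving isomorphisms from $M_x$ to $M$. Let $\mathrm{Ig}_1$ be its quotient by the automorphisms which are trivial modulo $p$. This is a finite \'etale cover of the smooth variety $C$. Transport of the flag gives a Hecke-equivariant map $\mathrm{Ig}_1\to\Flag_K$, whose image is $\zeta_n^{-1}(\zeta_n(x))$. By \cite[Theorem I]{DvH}, every Hecke orbit in $C$ is dense. Hence the closure of a Hecke orbit in $\mathrm{Ig}_1$ contains a connected component. We must show that Hecke operators are transitive on these components.

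Suppose first that $C$ is not basic. By \cite[Theorem A]{KS}, the space of locally constant functions on $\mathrm{Ig}$, in the limit over $K^p$, is the sum with multiplicity one of the automorphic characters of $\mathbf G(\AA)$ which are trivial on $\mathbf G(\RR)_+$. Since $\mathbf G$ is unramified at $p$, it satisfies weak approximation at $\{p,\infty\}$ \cite[Corollaire 3.5]{San}. Thus only the trivial character is trivial on $\mathbf G(\AA_f^p)$. A Hecke-invariant locally constant function is therefore constant.

If $C$ is basic, then $\mathrm{Ig}(k)=\mathbf I(\QQ)\backslash\mathbf I(\AA_f)/K^p$ for an inner form $\mathbf I$ of $\mathbf G$ with $\mathbf I(\AA_f^p)=\mathbf G(\AA_f^p)$ \cite[\S7.2]{XZ}. The group $\mathbf I_{\QQ_p}$ splits over an unramified extension. Hence $\mathbf I(\QQ)$ is dense in $\mathbf I(\QQ_p)$, again by \cite{San}, and transitivity follows.
\end{proof}

\subsection{Proof of the main result}

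\begin{theorem}\label{thm-main}
Assume that $S_K$ is proper or of Siegel-type. For every $c$, one has
\[
\Eff^c(\Flag_K)=\Eff^c(\Fcal_n)\qquad\text{and}\qquad\Eff^c(S_K)=\Eff^c(\Xcal_n).
\]
If $S_K$ is proper, then $\Eff^c(\zeta_n^{-1}(\Ycal))=\Eff^c(\Ycal)$ for every closed subset $\Ycal\subset\Fcal_n$.
\end{theorem}

\begin{proof}
Let $\Zcal\subset\Fcal_n$ be irreducible and closed, of codimension $c$. By (S1), each component of $\zeta_n^{-1}(\Zcal)$ has codimension $c$ and dominates $\Zcal$. By Proposition \ref{prop-stable}, the Hecke-finite subvarieties of codimension $c$ are exactly the components obtained in this way. We claim that the class of such a component $Z$ is a positive multiple of $[\Zcal]\in R^c$.

The union of the Hecke translates of $Z$ is closed and Hecke-stable, so it is the preimage of a closed subset. This subset contains $\Zcal$. Hence all components of $\zeta_n^{-1}(\Zcal)$ occur among the Hecke translates of $Z$, and their classes are positive multiples of $[Z]$. If $S_K$ is proper, $\zeta_n^*[\Zcal]$ is a positive combination of these components, and the claim follows.

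In the Siegel case, the polarized module $M$ extends $\zeta_n$ to a map $\zeta_n^\Sigma$ on the compactification. At a geometric point of the boundary, $M$ is the sum of the Dieudonn\'e module of the abelian part and an ordinary module. Each boundary stratum is smooth over a Siegel variety of smaller genus. The codimension $\langle2\rho,\mu-\nu_b\rangle$ of a central leaf \cite{Oort,Kim} does not change when an ordinary factor is added. Hence the preimage of a $k$-point of $\Xcal_n$ in a boundary stratum is empty, or has the same codimension as its preimage in $S_K$. In other words, the restriction of $\zeta_n^\Sigma$ to each stratum has fibers of the expected dimension. It follows that $(\zeta_n^\Sigma)^{-1}(\Zcal)$ meets the boundary in codimension greater than $c$ in $\Flag_K^\Sigma$. Thus $(\zeta_n^\Sigma)^*[\Zcal]$ is a positive combination of the closures of the components of $\zeta_n^{-1}(\Zcal)$. This proves the claim.

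For $c<d$, the assertions about $\Flag_K$ now follow from Theorem \ref{thm-degen}. For $c=d$, the preimage in $\Fcal_n$ of the closed flag stratum has codimension $d$, so both $\Eff^d(\Flag_K)$ and $\Eff^d(\Fcal_n)$ are the half-line spanned by a point. The same holds for a nonempty $\Ycal$ when $S_K$ is proper, provided that $\zeta_n^{-1}(\Ycal)$ contains a finite Hecke orbit. To find one, take a minimal nonempty closed subset of $\Ycal$. It consists of a single point. Its preimage is proper, and all automorphic line bundles are trivial on a finite cover of it, namely on $\mathrm{Ig}_1$. One of these bundles is ample, so the preimage is finite.

Finally, let $Z\subset S_K$ be a subvariety. Choose a subvariety of $\Flag_K$ which is generically finite over $Z$, approximate its class by Hecke-finite cycles, and push forward by $\pi$. The image of a Hecke-finite subvariety is Hecke-finite if its dimension does not drop. Hence $\Eff^c(S_K)$ is spanned by Hecke-finite subvarieties. The claim above holds for $S_K$ and $\Xcal_n$ with the same proof, and the result follows.
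\end{proof}

A convex cone and its closure have the same interior. Hence every rational class in the interior of $\Eff^c(\Flag_K)$ is represented, in the rational Chow group, by an effective combination of Hecke-finite subvarieties.

\subsection{Consequences}

We keep the assumptions of Theorem \ref{thm-main}.

\begin{corollary}\label{cor-lefschetz}
The cone of $r$-dimensional effective classes of $S_K$ is spanned, as a closed cone, by subvarieties of the union of the Newton strata with $\langle2\rho,\nu_b\rangle\leq r$. For the Siegel variety of genus $g\geq2r$, it is spanned by subvarieties of the supersingular locus.
\end{corollary}

\begin{proof}
A Hecke-stable closed subset of dimension $r$ is a union of central leaves. A leaf in the Newton stratum of $b$ has dimension $\langle2\rho,\nu_b\rangle$ \cite{Kim}. This gives the first assertion.

In the Siegel case, write the slopes as $\frac12\pm\nu_i$, with $\nu_1\geq\dots\geq\nu_g\geq0$. If $b$ is not supersingular, then $\sum\nu_i\geq\frac12$, because the break points of the Newton polygon are integral. By Chebyshev's sum inequality,
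\[
\langle2\rho,\nu_b\rangle=\sum_{i=1}^g2(g+1-i)\,\nu_i\ \geq\ (g+1)\sum_{i=1}^g\nu_i\ \geq\ \frac{g+1}2\ >\ r.\qedhere
\]
\end{proof}

We end with the case of divisors. For Siegel varieties, the next statement is contained in \cite{Kos2}.

\begin{corollary}\label{cor-cone}
The cones $\Ccal(k)$ and $\Ccal_{\zip}$ span the same closed convex cone in $X^*(T)_\RR$.
\end{corollary}

\begin{proof}
The inclusion $\Ccal_{\zip}\subset\Ccal(k)$ is given by pullback. The kernel of $X^*(T)_\RR\to R^1$ is spanned by characters whose line bundles are torsion on $\GF^\mu$, so it lies in the cone spanned by $\Ccal_{\zip}$. If $\lambda\in\Ccal(k)$, its image in $R^1$ lies in $\Eff^1(\Flag_K)=\Eff^1(\Fcal_n)$. It therefore suffices to show that every prime divisor of $\Fcal_n$ is the preimage of a divisor of $\GF^\mu$.

For a divisor outside the $\mu$-ordinary locus, this follows from (S2). The $\mu$-ordinary Ekedahl--Oort stratum is a single central leaf \cite{Wor}, and the automorphism group of the $\mu$-ordinary $G$-zip is finite. Hence the fiber of $\Xcal_n$ over this $G$-zip is finite and discrete. It is irreducible by (S2), so it is a point. Thus $\Fcal_n\to\GF^\mu$ is a homeomorphism over the $\mu$-ordinary locus, which settles the remaining divisors.
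\end{proof}

\end{document}
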